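\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bc}{\mathbf c}
\newcommand{\bk}{\mathbf k}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\e}{\varepsilon}

\title{Algebraic independence of lacunary series at algebraic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A lacunary number is the value, at a nonzero algebraic point of the open unit disc, of a power series with Hadamard gaps and finitely many distinct algebraic coefficients. Corvaja and Zannier proved that these numbers are transcendental. We show that lacunary numbers are algebraically independent as soon as they are linearly independent together with $1$ over the algebraic numbers. The series and the points are arbitrary. The proof carries the nested gaps technique of Bradshaw and Ghidelli to all algebraic points, where it serves to lower the degree of a relation.
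\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We call \emph{lacunary number} any sum
\[
\xi=\sum_{k=1}^\infty \frac{c_k}{q^{n_k}},
\]
where the base $q$ is algebraic with $|q|>1$, the coefficients $c_k$ belong to a finite set of nonzero algebraic numbers, and the exponents are positive integers that satisfy Hadamard's condition
\begin{equation}\label{eq:hadamard}
\liminf_{k\to\infty}\ n_{k+1}/n_k>1.
\end{equation}
Each lacunary number is transcendental \cite{CZ}. Several of them may be tied by a linear relation when their terms cancel, as in $\sum_k q^{-2^k}-\sum_k (q^2)^{-2^k}=q^{-2}$. We prove that linear relations are the only obstruction to algebraic independence.

\begin{theorem}\label{thm:main}
Let $\xi_1,\dots,\xi_m$ be lacunary numbers, each with its own base, coefficients and exponents. If $1,\xi_1,\dots,\xi_m$ are linearly independent over $\overline\Q$, then $\xi_1,\dots,\xi_m$ are algebraically independent.
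\end{theorem}

Thus the ideal of all relations between given lacunary numbers is generated by polynomials of degree one. These in turn come from cancellation within blocks of boundedly many terms (Remark~\ref{rmk:linear}). The theorem becomes false if the coefficients, or the number of exponents in a dyadic interval, are allowed to grow, however slowly (Remark~\ref{rmk:sharp}). Its hypothesis is usually easy to check.

\begin{corollary}\label{cor:examples}
Lacunary numbers $\xi_1,\dots,\xi_m$ are algebraically independent in each of the following cases:
\begin{enumerate}[(i)]
\item their bases are pairwise multiplicatively independent;
\item the exponents of $\xi_i$ are $\lfloor\rho_i^k\rfloor$, where $\rho_1,\dots,\rho_m>1$ are pairwise multiplicatively independent real numbers;
\item they all have the exponents $\lfloor e^k\rfloor$, and their bases are distinct real numbers greater than $1$.
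\end{enumerate}
\end{corollary}

For a single series we can admit unbounded coefficients and include all derivatives.

\begin{theorem}\label{thm:derivatives}
Let $f(z)=\sum_k c_kz^{n_k}$ satisfy \eqref{eq:hadamard}, where the $c_k$ are nonzero elements of a number field, of logarithmic height $o(n_k)$. Let $z_1,\dots,z_r$ be pairwise multiplicatively independent algebraic numbers with $0<|z_i|<1$. Then the numbers $f^{(j)}(z_i)$, for $1\le i\le r$ and $j\ge0$, are algebraically independent.
\end{theorem}

Both theorems rest on a nested gaps argument, and the only deep input is Evertse's inequality for sums of $S$-units. When the ratios $n_{k+1}/n_k$ are bounded, Proposition~\ref{prop:measure} refines Theorem~\ref{thm:derivatives} to a measure of algebraic independence.

\subsection{Notation}
Throughout, $K\subset\C$ is a number field of degree $D$ and $\Gamma$ is a finitely generated subgroup of $K^\times$. We write $h$ for the absolute logarithmic Weil height. For a vector or a polynomial, $h$ is the largest height of its entries or coefficients. We use Northcott's theorem, the rules $h(xy)\le h(x)+h(y)$ and $h(x+y)\le h(x)+h(y)+\log2$, and Liouville's inequality
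\begin{equation}\label{eq:liouville}
e^{-Dh(x)}\le |x|\le e^{Dh(x)}\qquad(x\in K^\times).
\end{equation}
Vectors carry the maximum norm. We put $K[Y]=K[Y_1,\dots,Y_m]$ and $\partial_\bv=\sum_i v_i\,\partial/\partial Y_i$, and we agree that $-\log0=+\infty$.

Many statements concern a sequence of real numbers $A\to\infty$, together with other objects that vary along it. The index of the sequence is omitted. The symbols $o$ and $O$ and the word ``eventually'' refer to this sequence.

\section{Remarks on the proof and on earlier work}

Our starting point is Ghidelli's paper \cite{Gh} on the numbers $\theta_\ell(q)=\sum_n q^{-n^\ell}$, which are expected to be transcendental at algebraic $q$. For integers $q\ge2$ and $\ell\in\{3,4\}$ he shows that they are not algebraic of degree at most $\ell$. His tool, developed from Bradshaw's thesis \cite{Br}, is the following. A polynomial relation is expanded as a series whose sum is zero. A partial sum that ends at a long gap is too small for its denominator, so it vanishes. Two such gaps force the block between them to vanish, and this is then shown to be impossible. Related arguments appear in \cite{Er,BBCP}.

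Reasoning of this kind extends to Pisot and Salem bases, where it yields algebraic independence for certain sparse series with positive coefficients; see \cite{KOT} and the work of Kaneko cited there. At a base such as $3/2$, however, the denominators are too large. Corvaja and Zannier \cite{CZ} reached all algebraic bases under condition \eqref{eq:hadamard}. They applied the Subspace Theorem to a truncation of the series and to many of the terms that follow it. This gives transcendence and linear independence. Nguyen \cite{Ng} has recently added transcendence measures.

At general algebraic points, algebraic independence has been available mainly in two situations. When $n_{k+1}/n_k\to\infty$, Nishioka \cite{Ni87} gave a criterion for the values and derivatives of a series, using Evertse's inequality. When the exponents are geometric progressions or suitable linear recurrences, there are functional equations and Mahler's method applies \cite{LvdP,Ni94,Ta}; for the present state of that method see \cite{AF,NTT}. The difficulty of the general Hadamard case is noted in the introduction of \cite{KOT}. Theorem~\ref{thm:main} settles that case for coefficients in a finite set.

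The proof has three steps. First, as in \cite{CZ}, we cut the series at a level $A$ and treat the later terms as $S$-units. In the Taylor expansion of a relation of degree $d$ about the truncation, only $O((\log L)^d)$ terms occur up to level $LA$. The resulting gaps are long enough for Evertse's inequality to replace the comparison with a denominator. Second, the block between two gaps is a polynomial of degree at most $d-1$ in the truncation. Lowering the degree by comparing truncations is a familiar step when $n_{k+1}/n_k\to\infty$; see for instance \cite[Lemma~2.1]{LH}. Under \eqref{eq:hadamard} alone, the block also contains products of terms, and its coefficients have height comparable to $A$. The third step, carried out in Lemmas~\ref{lem:separation} and~\ref{lem:exact}, extracts an exact relation from these moving polynomials.

We do not prove that $\theta_\ell(q)$ is transcendental for any $\ell\ge3$, nor do we improve the known bounds for its degree. The number of $\ell$-th powers in $[A,2A]$ is unbounded, whereas we can use Evertse's inequality only for a bounded number of terms. That inequality also makes our estimates ineffective.

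\section{Key results on sums of $S$-units}

Normalize the absolute values $\|\cdot\|_v$ of $K$ so that the product formula holds and $\prod_v\max\{1,\|x\|_v\}=e^{Dh(x)}$. Fix a finite set $S$ of places, containing the infinite ones, such that $\Gamma$ consists of $S$-units. Put
\[
N_S(x)=\prod_{v\in S}\|x\|_v,\qquad H_S(x_1,\dots,x_t)=\prod_{v\in S}\max_i\|x_i\|_v .
\]
The next statement is \cite[Theorem~2]{Ev}, in the form given in \cite[Proposition~6.2.1]{EG}.

\begin{theorem}[Evertse]\label{thm:evertse}
For $t\ge1$ and $\delta>0$ there is $c_0=c_0(K,S,t,\delta)>0$ with the following property. If $x_1,\dots,x_t$ are $S$-integers with no vanishing nonempty subsum, and $\emptyset\ne S'\subseteq S$, then
\[
\prod_{i=1}^tN_S(x_i)\prod_{v\in S'}\|x_1+\dots+x_t\|_v\ \ge\ c_0\,H_S(x_1,\dots,x_t)^{-\delta}\prod_{v\in S'}\max_i\|x_i\|_v .
\]
\end{theorem}

We use it through the following lemma. What matters is that the factor multiplying $B$ is polynomial in $T$.

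\begin{lemma}\label{lem:units}
For $T\ge1$ and $\e>0$ there is $c=c(K,\Gamma,T,\e)>0$ with the following property. Let $\Sigma=\sum_{i=1}^tb_i\gamma_i$, where $1\le t\le T$, $b_i\in K$, $\gamma_i\in\Gamma$, $h(b_i)\le B$ and $h(\gamma_i)\le G$. Put
\[
\Lambda=6D^2T^2B+\e G+c .
\]
\begin{enumerate}[(i)]
\item Either $\Sigma=0$ or $|\Sigma|\ge e^{-\Lambda}\min_i|\gamma_i|$.
\item If $I\subseteq\{1,\dots,t\}$ and $h(\gamma_i/\gamma_j)>\Lambda$ whenever $i\in I$ and $j\notin I$, then $|\sum_{i\in I}b_i\gamma_i|\le e^\Lambda|\Sigma|$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $O(1)$ depends only on $K,\Gamma,T,\e$. We may discard the terms with $b_i=0$. Let $\Delta$ be the product of the leading coefficients of the minimal polynomials of the $b_i$ over $\mathbb Z$, so that $\log\Delta\le DTB$. The numbers $x_i=\Delta b_i\gamma_i$ are $S$-integers, and $h(\Delta b_i)\le2DTB$. Hence, for every nonempty set $J$ of indices,
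\[
\sum_{i\in J}\log N_S(x_i)\le2D^2T^2B,\qquad \log H_S\big((x_i)_{i\in J}\big)\le2D^2T^2B+DTG .
\]
Partition the indices into sets $J_1,\dots,J_p$ that give minimal vanishing subsums and a remainder $J_0$, possibly empty, that has no vanishing subsum.

If $J_0\neq\emptyset$, apply Theorem~\ref{thm:evertse} to $(x_i)_{i\in J_0}$, whose sum is $\Delta\Sigma$. Take $\delta=\min\{1/2,\e/(DT)\}$, and let $S'$ consist of the place at which $\|\cdot\|_v$ is $|\cdot|$ or $|\cdot|^2$. We get
\begin{equation}\label{eq:J0}
|b_i\gamma_i|\le|\Sigma|\exp\big(3D^2T^2B+\e G+O(1)\big)\qquad(i\in J_0).
\end{equation}
Since $|b_i|\ge e^{-DB}$, this proves (i).

Now let $J$ be one of $J_1,\dots,J_p$, and remove one index $j_0$ from it. The remaining $x_i$ have no vanishing subsum and add up to $-x_{j_0}$. By Theorem~\ref{thm:evertse} with $S'=S$ and $\delta=1/2$, they satisfy $\log H_S\le4D^2T^2B+O(1)$. Restoring $x_{j_0}$ increases $\log H_S$ by at most $D\log T$. As the $x_i$ are $S$-integers, we have $Dh(x_i/x_j)\le\log H_S((x_l)_{l\in J})$ for $i,j\in J$. Therefore
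\[
h(\gamma_i/\gamma_j)\le4DT^2B+2B+O(1)\le\Lambda\qquad(i,j\in J).
\]
In the situation of (ii), it follows that each of $J_1,\dots,J_p$ lies in $I$ or in its complement. The sum over $I$ then equals the sum over $I\cap J_0$, which is bounded by \eqref{eq:J0}.
\end{proof}

\section{Lacunary systems and tail bounds}

It is convenient to merge all the series into a single one with vector coefficients.

\begin{definition}\label{def:system}
A \emph{lacunary system} is a countable family of pairs $(\bc_k,\gamma_k)\in K^m\times\Gamma$ whose \emph{weights} $w_k=-\log|\gamma_k|$ satisfy, for some $\kappa\ge1$:
\begin{enumerate}[(i)]
\item $w_k\ge1/\kappa$ and $h(\gamma_k)\le\kappa w_k$;
\item each interval $[x,2x]$ contains $w_k$ for at most $\kappa$ indices $k$;
\item $h(\bc_k)=o(w_k)$ as $w_k\to\infty$.
\end{enumerate}
Its \emph{sum} and its \emph{truncations} are
\[
\bxi=\sum_k\bc_k\gamma_k\in\C^m,\qquad \bx(A)=\sum_{w_k\le A}\bc_k\gamma_k\in K^m .
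\]
\end{definition}

Given lacunary numbers $\xi_i=\sum_kc_{i,k}q_i^{-n_{i,k}}$, let $K$ contain the bases and the coefficients, and let $\Gamma$ contain the bases. If $\mathbf e_i$ denotes the $i$-th unit vector, the pairs $(c_{i,k}\mathbf e_i,\,q_i^{-n_{i,k}})$, indexed by $(i,k)$, form a lacunary system with sum $(\xi_1,\dots,\xi_m)$. We call it the \emph{associated system}.

From now on a lacunary system is fixed. We are free to enlarge $\Gamma$.

\begin{lemma}\label{lem:truncation}
There is $C_0$ such that $h(\bx(A))\le C_0A$ for all $A\ge1$. Moreover $|\bxi-\bx(A)|\le e^{-A+o(A)}$ as $A\to\infty$.
\end{lemma}

\begin{proof}
Each term adds at most $h(\bc_k)+h(\gamma_k)+\log2=O(w_k)$ to the height, and $\sum_{w_k\le A}w_k\le2\kappa A$. This gives the first claim. For fixed $0<\eta<1/2$ and large $A$, the definition and \eqref{eq:liouville} give
\begin{equation}\label{eq:eta}
|\bc_k|\le e^{\eta w_k}\ \text{ for }w_k>A,\qquad \sum_{w_k>A}e^{-\eta w_k}\le1 .
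\end{equation}
So the series converges absolutely and $|\bxi-\bx(A)|\le e^{-(1-2\eta)A}$.
\end{proof}

Fix $d\ge1$. A \emph{tuple of level $A$} is an ordered tuple of indices $\bk=(k_1,\dots,k_s)$ with $0\le s\le d$ and all $w_{k_i}>A$. For $Q\in K[Y]$ of degree at most $d$ we put
\[
\gamma_\bk=\gamma_{k_1}\cdots\gamma_{k_s},\qquad w_\bk=w_{k_1}+\dots+w_{k_s},\qquad Q_\bk=\frac1{s!}\,\partial_{\bc_{k_1}}\cdots\partial_{\bc_{k_s}}Q .
\]
Then $|\gamma_\bk|=e^{-w_\bk}$ and $h(\gamma_\bk)\le\kappa w_\bk$. Taylor's formula reads
\begin{equation}\label{eq:taylor}
Q(\bxi)=\sum_{\bk\text{ of level }A}\gamma_\bk\,Q_\bk(\bx(A)).
\end{equation}

\begin{lemma}\label{lem:tail}
There is $C_1$, depending only on the system and on $d$, with the following property. Fix $L\ge1$, let $A\to\infty$, and let $Q$ vary with $\deg Q\le d$ and $h(Q)=o(A)$. For tuples of level $A$:
\begin{enumerate}[(i)]
\item at most $T(L):=(1+\kappa\log_2(2L))^d$ of them satisfy $w_\bk\le LA$;
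\item for these, $h(Q_\bk)=o(A)$ and eventually $h(Q_\bk(\bx(A)))\le C_1A$;
\item $\sum_{w_\bk>W}|\gamma_\bk Q_\bk(\bx(A))|\le e^{-W+o(A)}$, uniformly for $0\le W\le LA$.
\end{enumerate}
\end{lemma}

\begin{proof}
At most $\kappa\log_2(2L)$ indices have their weight in $(A,LA]$, which gives (i). For these indices $h(\bc_k)=o(A)$, so $h(Q_\bk)=o(A)$. The number $Q_\bk(\bx(A))$ is then a sum of at most $\binom{m+d}{d}$ terms of height at most $dC_0A+o(A)$, which gives (ii). Finally, $\bx(A)$ is bounded and the coefficients of $Q$ have modulus at most $e^{o(A)}$. By \eqref{eq:eta} we have $|Q_\bk(\bx(A))|\le e^{\eta w_\bk+o(A)}$, uniformly in $\bk$. The sum in (iii) is therefore at most
\[
e^{-(1-2\eta)W+o(A)}\sum_\bk e^{-\eta w_\bk}\le(d+1)\,e^{-W+2\eta LA+o(A)},
\]
and $\eta$ is arbitrarily small.
\end{proof}

\section{A nested gaps principle for algebraic independence}

We shall meet polynomials whose coefficients have height of order $A$ only because they involve elements of $\Gamma$. These elements can be factored out as follows.

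\begin{remark}\label{rmk:group}
Let $A\to\infty$ and let $P=\sum_ig_iQ_i\ne0$ be a sum of boundedly many terms, with $g_i\in\Gamma$, $h(g_i)=O(A)$, $\deg Q_i\le d$ and $h(Q_i)=o(A)$. Pass to a subsequence on which the number of terms is constant and all the ratios $h(g_i/g_j)/A$ converge. Declare $i$ and $j$ equivalent if the limit is $0$. Choose one of the $g_i$ in each class, and call it $u_j$ for the $j$-th class. Then
\[
P=\sum_ju_jP_j,\qquad P_j=\sum_{i\text{ in class }j}(g_i/u_j)\,Q_i,\qquad h(P_j)=o(A).
\]
On a further subsequence each $P_j$ is always zero or never zero, and we discard those that are zero. After one more extraction and a renumbering, $|u_1|\ge|u_j|$ for all remaining $j$. We say that $P$ has been \emph{grouped}.
\end{remark}

The next lemma shows that different classes cannot cancel each other at $\bxi$.

\begin{lemma}\label{lem:separation}
Fix $t$ and let $A\to\infty$. For $1\le j\le t$ let $u_j\in\Gamma$ and $P_j\in K[Y]$ satisfy $h(u_j)=O(A)$, $\deg P_j\le d$ and $h(P_j)=o(A)$. Suppose that $|u_j|\le|u_1|$ and $\liminf h(u_j/u_1)/A>0$ for $j\ge2$, and that eventually
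\[
\Big|\sum_{j=1}^tu_jP_j(\bxi)\Big|\le|u_1|\,e^{-A/2}.
\]
Then there is $\tau>0$ such that eventually $|P_1(\bxi)|\le e^{-\tau A}$.
\end{lemma}

\begin{proof}
We may assume that $u_1=1$. Fix $0<\sigma\le1/2$ so small that, with $W=\sigma A$, we eventually have $h(u_j)\ge4\kappa W$ for $j\ge2$. Then fix $L\ge1$ so large that
\[
6D^2t^2T(L)^2C_1\le L/4,
\]
and put $A'=W/L$. Note that $h(P_j)=o(A')$. We expand each $P_j(\bxi)$ by \eqref{eq:taylor} at the level $A'$ and keep the tuples of weight at most $W$:
\[
\Sigma_j=\sum_{w_\bk\le W}u_j\gamma_\bk\,(P_j)_\bk(\bx(A')),\qquad\Sigma=\Sigma_1+\dots+\Sigma_t .
\]
Lemma~\ref{lem:tail}(iii) gives $|u_jP_j(\bxi)-\Sigma_j|\le e^{-W+o(A)}$, and hence $|\Sigma|\le e^{-W+o(A)}$.

Apply Lemma~\ref{lem:units} to $\Sigma$, with the elements $u_j\gamma_\bk\in\Gamma$ and with $T=t\,T(L)$, $B=C_1W/L$ and $G=O(A)$. If $\e$ is small enough, then eventually $\Lambda\le W/2$. For $j\ge2$ and any two retained tuples,
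\[
h(u_j\gamma_\bk/\gamma_{\bk'})\ge4\kappa W-2\kappa W>\Lambda .
\]
Part (ii) of that lemma now gives $|\Sigma_1|\le e^{-W/2+o(A)}$. So we may take $\tau=\sigma/3$.
\end{proof}

\begin{definition}
An \emph{approximate relation} of degree at most $d$ is a sequence of nonzero $Q\in K[Y]$ with $\deg Q\le d$ and
\[
\frac{-\log|Q(\bxi)|}{1+h(Q)}\longrightarrow+\infty .
\]
It is \emph{sparse of length $t$} if its members can be written as $Q=\sum_{i=1}^tg_iY^{\mu_i}$, with monomials of degree at most $d$, not necessarily distinct, and with the $g_i$ in a fixed finitely generated subgroup of $K^\times$, in such a way that the same limit holds with $\max_ih(g_i)$ in place of $h(Q)$.
\end{definition}

By \eqref{eq:liouville} there is no approximate relation of degree $0$. We can now state the principle. It says that a relation either involves a linear cancellation between two gaps or gives rise to an approximate relation of smaller degree.

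\begin{theorem}[Nested gaps at algebraic points]\label{thm:principle}
There is $L_0\ge1$, depending only on the system and on $d$, with the following property. Fix $L_1\ge L_0$ and $L_2\ge2L_1$. Let $A\to\infty$, and let $R\in K[Y]$ vary so that
\[
\deg R=d,\qquad h(R)=o(A),\qquad -\log|R(\bxi)|/A\to+\infty .
\]
Write $R^*$ for the homogeneous part of $R$ of degree $d$. Then at least one of the following holds.
\begin{enumerate}[(a)]
\item Eventually there are $W_1\in[L_1A,2L_1A]$ and $W_2\in[L_2A,2L_2A]$ such that $\bv=\bx(W_2)-\bx(W_1)$ satisfies $\partial_\bv R^*=0$.
\item There is an approximate relation of degree at most $d-1$.
\end{enumerate}
If $R$ and the $\bc_k$ range over finite sets, the relation in (b) can be taken sparse.
\end{theorem}

\begin{proof}
Since $T(2L)=O((\log2L)^d)$, we can choose $L_0$ so that
\begin{equation}\label{eq:L0}
\frac{L}{T(2L)+1}\ge6D^2C_1T(2L)^2+2\qquad\text{for all }L\ge L_0 .
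\end{equation}
All tuples below have level $A$. Put $\Sigma(W)=\sum_{w_\bk\le W}\gamma_\bk R_\bk(\bx(A))$.

Let $L$ be $L_1$ or $L_2$, and let $T=\lfloor T(2L)\rfloor$. Divide $(LA,2LA]$ into $T+1$ half-open intervals of length $g=LA/(T+1)$. One of them, say $(W,W+g]$, contains no $w_\bk$. Because of this gap, \eqref{eq:taylor} and Lemma~\ref{lem:tail}(iii) give
\[
|\Sigma(W)|\le|R(\bxi)|+e^{-W-g+o(A)}=e^{-W-g+o(A)}.
\]
Apply Lemma~\ref{lem:units}(i) with $B=C_1A$, $G=2\kappa LA$ and $\e=1/(2\kappa L)$. By \eqref{eq:L0} we have $\Lambda\le g-A+O(1)$. So if $\Sigma(W)\ne0$, then $|\Sigma(W)|\ge e^{-W-g+A-O(1)}$. Hence eventually $\Sigma(W)=0$.

We have found $W_i\in[L_iA,2L_iA]$ with $\Sigma(W_1)=\Sigma(W_2)=0$. The polynomial
\[
P=\sum_{W_1<w_\bk\le W_2}\gamma_\bk R_\bk
\]
therefore vanishes at $\bx(A)$. The empty tuple does not occur in this sum, so every summand has degree at most $d-1$. Only tuples of length one contribute in degree $d-1$. Since $W_1\ge A$, the homogeneous part of $P$ of that degree is
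\[
\sum_{W_1<w_k\le W_2}\gamma_k\,\partial_{\bc_k}R^*=\partial_\bv R^* .
\]

Suppose that (a) fails. Then $P\ne0$ along a subsequence. By Lemma~\ref{lem:tail} we can group it as in Remark~\ref{rmk:group}, say $P=\sum_ju_jP_j$. From $h(P_j)=o(A)$ and Lemma~\ref{lem:truncation} we get
\[
|P(\bxi)|=|P(\bxi)-P(\bx(A))|\le\sum_j|u_j|\,|P_j(\bxi)-P_j(\bx(A))|\le|u_1|\,e^{-A+o(A)} .
\]
Lemma~\ref{lem:separation} yields $|P_1(\bxi)|\le e^{-\tau A}$. As $P_1\ne0$, $\deg P_1\le d-1$ and $h(P_1)=o(A)$, this proves (b).

If $R$ and the $\bc_k$ range over finite sets, then so do the $R_\bk$. In that case $P_1$ is a sum of boundedly many terms $a\,(\gamma_\bk/u_1)Y^\mu$, with $a$ in a finite subset of $K^\times$ and $h(\gamma_\bk/u_1)=o(A)$. On a subsequence the number of terms is constant, so the relation is sparse.
\end{proof}

\section{From approximate relations to exact ones}

Approximate relations may exist although no exact relation does, as Liouville's number shows. Sparse ones behave better.

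\begin{lemma}\label{lem:exact}
If there is a sparse approximate relation of degree at most $d$, then $Q(\bxi)=0$ for some nonzero $Q\in K[Y]$ of degree at most $d$.
\end{lemma}

\begin{proof}
Take such a relation $Q=\sum_{i=1}^tg_iY^{\mu_i}$ with the least possible length $t$, and enlarge $\Gamma$ so that it contains the $g_i$. Division by $g_1$ at most doubles $\max_ih(g_i)$ and changes $\log|Q(\bxi)|$ by at most $Dh(g_1)$. So we may assume that $g_1=1$. Put $A=\max_ih(g_i)$.

Suppose that $A\to\infty$, and group $Q=\sum_ju_jP_j$ as in Remark~\ref{rmk:group}. There are at least two classes, because $g_1=1$ while some $g_i$ has height $A$. Thus $P_1$ is a nonzero sum of fewer than $t$ terms $gY^\mu$, with $g\in\Gamma$ and $h(g)=o(A)$. Since $|u_1|\ge e^{-DA}$ and $-\log|Q(\bxi)|/A\to+\infty$, Lemma~\ref{lem:separation} applies and gives $|P_1(\bxi)|\le e^{-\tau A}$. So $P_1$ is a shorter sparse approximate relation, which is impossible.

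Hence $A$ is bounded on a subsequence. By Northcott's theorem $Q$ is constant on a further subsequence, and then $Q(\bxi)=0$.
\end{proof}

\section{Proof of Theorem 1.1}

We prove the following more precise statement.

\begin{proposition}\label{prop:main}
Suppose that the $\bc_k$ range over a finite set and that the coordinates of $\bxi$ are algebraically dependent. Then there are a nonzero linear form $\lambda$ with coefficients in $K$ and positive numbers $V_j\to\infty$ such that, for all large $j$,
\[
V_j\le V_{j+1}\le4V_j\qquad\text{and}\qquad\lambda(\bx(V_j))=\lambda(\bxi).
\]
In particular $\lambda(\bxi)\in K$.
\end{proposition}

\subsection{Choice of parameters.}
Let $R\in K[Y]$ be a nonzero polynomial of least degree $d\ge1$ with $R(\bxi)=0$. Pick a monomial $Y^\mu$ that occurs in some $\partial R^*/\partial Y_i$, and let $\lambda(\bv)$ be the coefficient of $Y^\mu$ in $\partial_\bv R^*$. This is a nonzero linear form in $\bv$. By Lemma~\ref{lem:truncation} there is $C_2>0$ with $h(\lambda(\bx(W)))\le C_2W$ for $W\ge1$. We take
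\[
L_1=L_0,\qquad L_2=(6DC_2+2)L_1,\qquad A=2^j\quad(j=1,2,\dots).
\]

\subsection{A vanishing block at every scale.}
Apply Theorem~\ref{thm:principle} to the fixed polynomial $R$. By Lemma~\ref{lem:exact} and the minimality of $d$, there is no sparse approximate relation of degree at most $d-1$. So alternative (a) holds. For every large $j$ we obtain
\[
V_j\in[L_12^j,L_12^{j+1}]\quad\text{and}\quad V_j'\ge L_22^j\quad\text{with}\quad\lambda(\bx(V_j))=\lambda(\bx(V'_j)).
\]
Call this common value $\beta_j$. Clearly $V_j\le V_{j+1}\le4V_j$.

\subsection{Conclusion.}
The first expression for $\beta_j$ bounds its height, and the second shows that it is close to $\lambda(\bxi)$:
\[
h(\beta_j)\le C_2L_12^{j+1},\qquad|\lambda(\bxi)-\beta_j|\le\exp\big(-(L_2+o(1))2^j\big).
\]
So $\beta_{j+1}-\beta_j$ has height at most $6C_2L_12^j+\log2$ and modulus at most $\exp(-(L_2+o(1))2^j)$. By \eqref{eq:liouville} and the choice of $L_2$, it is zero for large $j$. The sequence $\beta_j$ is thus eventually equal to its limit $\lambda(\bxi)$. This proves Proposition~\ref{prop:main}, and Theorem~\ref{thm:main} is the case of the associated system.\qed

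\begin{remark}\label{rmk:linear}
Let the $\bc_k$ range over a finite set, and let $\lambda$ be any linear form with algebraic coefficients. Enlarge $K$ and apply the proposition to the system $(\lambda(\bc_k),\gamma_k)$, for which $m=1$. We find that $\lambda(\bxi)$ is algebraic if and only if a tail of $\sum_k\lambda(\bc_k)\gamma_k$, ordered by weight, splits into consecutive blocks of bounded length with sum zero. This linear criterion is essentially that of Corvaja and Zannier \cite{CZ}. Together with Theorem~\ref{thm:main}, it describes all algebraic relations between lacunary numbers.
\end{remark}

\section{Isolated terms and examples}

Call a set $\mathcal I$ of indices \emph{isolated} if there is $\sigma>0$ such that, for all but finitely many $k\in\mathcal I$, we have $h(\gamma_k/\gamma_{k'})\ge\sigma w_k$ for every index $k'\ne k$ of the system.

\begin{lemma}\label{lem:isolated}
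Let $\mathcal I$ be isolated, fix $L>1$ and let $A\to\infty$. Suppose that $\sum_{A<w_k\le LA}b_k\gamma_k=0$, with $b_k\in K$ and $h(b_k)=o(A)$. Then eventually $b_k=0$ for each $k\in\mathcal I$ that occurs in the sum.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:units}(ii) with $I=\{k\}$, $G=\kappa LA$ and $\e=\sigma/(2\kappa L)$. It applies because $\Lambda=\sigma A/2+o(A)$.
\end{proof}

\begin{proposition}\label{prop:isolated}
Let $\xi_1,\dots,\xi_m$ be lacunary numbers. Suppose that for each $i$ the associated system has an infinite isolated set of indices of the form $(i,k)$. Then $\xi_1,\dots,\xi_m$ are algebraically independent.
\end{proposition}

\begin{proof}
Otherwise Proposition~\ref{prop:main} gives $\lambda\ne0$ with $\lambda(\bx(V_{j+1})-\bx(V_j))=0$ for large $j$. Lemma~\ref{lem:isolated}, with $A=V_j$ and $L=4$, shows that $\lambda(\mathbf e_i)=0$ for every $i$, a contradiction.
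\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
(i) If $q,q'\in\Gamma$ are multiplicatively independent, then
\begin{equation}\label{eq:norm}
h(q^aq'^{\,b})\gg\max\{|a|,|b|\}\qquad(a,b\in\mathbb Z).
\end{equation}
Indeed $2Dh(x)=\sum_{v\in S}|\log\|x\|_v|$ on $\Gamma$, and the logarithmic vectors of $q$ and $q'$ are linearly independent over $\mathbb R$ by Dirichlet's $S$-unit theorem. Two terms of the same series have a quotient of height $|n_k-n_l|\,h(q)$, which is $\gg n_k$ for large $k$ by \eqref{eq:hadamard}. So the set of all indices is isolated.

(ii) We have $\log w_{i,k}=k\log\rho_i+\log\log|q_i|+o(1)$. For $j\ne i$ the sequence $k\log\rho_i/\log\rho_j$ is equidistributed modulo $1$. Hence, if $\sigma_0>0$ is small enough, there are infinitely many $k$ with $|\log w_{i,k}-\log w_{j,l}|\ge\sigma_0$ for all $(j,l)\ne(i,k)$. These indices form an isolated set, because $Dh(\gamma_{i,k}/\gamma_{j,l})\ge|w_{i,k}-w_{j,l}|$ by \eqref{eq:liouville}.

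(iii) We claim that the set of all indices is isolated. If not, then for some fixed $i,j$ we have $h(q_i^{n_k}q_j^{-n_l})=o(n_k)$ along a sequence with $k\to\infty$ and $(j,l)\ne(i,k)$. By \eqref{eq:norm} the number $r=\log q_i/\log q_j$ is rational. By \eqref{eq:liouville} we have $n_l/n_k\to r$, so eventually $e^{l-k}=r$. Since $e$ is transcendental, this forces $l=k$ and $q_i=q_j$, a contradiction.
\end{proof}

\begin{remark}\label{rmk:sharp}
Let $N_1<N_2<\cdots$ be positive integers with $N_{k+1}/N_k\to\infty$. The numbers $\xi_1=\sum_{k\text{ odd}}2^{-N_k}$ and $\xi_2=\sum_{k\text{ even}}2^{-N_k}$ are algebraically independent by Proposition~\ref{prop:isolated}. So $1,\xi_1,\xi_2,\xi_1\xi_2$ are linearly independent over $\overline\Q$. On the other hand
\[
\xi_1\xi_2=\sum_{k\ge2}\ \sum_{\substack{j<k\\ k-j\text{ odd}}}2^{-N_k-N_j}=\sum_{k\ge2}c_k\,2^{-N_k-N_{k-1}},
\]
with integers $1\le c_k\le2^{N_{k-1}}$. The first expansion has coefficients $1$ and fewer than $k$ exponents near $N_k$. The second satisfies \eqref{eq:hadamard}. If $N_k$ grows fast enough, both $k$ and $c_k$ eventually stay below any prescribed function of $N_k$ that tends to infinity. Thus neither kind of growth can be allowed in Theorem~\ref{thm:main}.
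\end{remark}

\section{Derivatives and a measure of algebraic independence}

Let $f$ and $z_1,\dots,z_r$ be as in Theorem~\ref{thm:derivatives}, and fix $J\ge0$. We index coordinates by the pairs $(i,j)$ with $1\le i\le r$ and $0\le j\le J$. Put $\gamma_{i,k}=z_i^{n_k}$. Let $\bc_{i,k}$ be the vector with entry
\[
c_k\,z_i^{-j}\,n_k(n_k-1)\cdots(n_k-j+1)
\]
in position $(i,j)$ for $0\le j\le J$, and with zeros elsewhere. This is a lacunary system with sum $\bxi=(f^{(j)}(z_i))_{i,j}$. As in the proof of Corollary~\ref{cor:examples}(i), the set of all its indices is isolated.

\begin{proposition}\label{prop:measure}
Suppose that $n_{k+1}/n_k$ is bounded. For each $d$ there is $C>0$ such that
\[
|R(\bxi)|\ge H^{-C}
\]
for every $H\ge2$ and every nonzero polynomial $R$ of degree at most $d$ whose coefficients are integers of modulus at most $H$.
\end{proposition}

\begin{proof}
It is enough to show that there is no approximate relation of any degree. Otherwise take one of least degree $d\ge1$. After passing to a subsequence, its members $R$ have degree exactly $d$. Choose $A$ so that $A/(1+h(R))$ tends to infinity slowly enough that $-\log|R(\bxi)|/A\to+\infty$. Put $L_1=L_0$. Since $n_{k+1}/n_k$ is bounded, we can fix $L_2$ so that, for large $A$ and each $i$, the interval $(2L_1A,L_2A]$ contains at least $J+1$ of the weights $w_{i,k}$.

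Alternative (b) of Theorem~\ref{thm:principle} is excluded by the minimality of $d$, so (a) holds. Let $\lambda(\bv)$ be the coefficient in $\partial_\bv R^*$ of a monomial that occurs in some partial derivative of $R^*$. The form $\lambda$ varies with $A$, but it is nonzero and has height $o(A)$. By (a),
\[
\sum_{W_1<w_{i,k}\le W_2}\lambda(\bc_{i,k})\,\gamma_{i,k}=0 ,
\]
and by Lemma~\ref{lem:isolated} every term of this sum is eventually zero. For each $i$, the quantity
\[
\lambda(\bc_{i,k})/c_k=\sum_{j=0}^J\lambda_{i,j}\,z_i^{-j}\,n_k(n_k-1)\cdots(n_k-j+1)
\]
is thus a polynomial in $n_k$ of degree at most $J$ with at least $J+1$ zeros. So all the coefficients $\lambda_{i,j}$ of $\lambda$ vanish, a contradiction.
\end{proof}

The case of unbounded ratios needs no nested gaps. We treat it in the manner of Nishioka \cite{Ni87}.

\begin{proof}[Proof of Theorem~\ref{thm:derivatives}]
By Proposition~\ref{prop:measure} we may assume that $n_k/n_{k-1}\to\infty$ along some sequence of $k$. Suppose that, for some $J$, there is a nonzero $R\in K[Y]$ with $R(\bxi)=0$, and take $R$ of least degree. Discard the points $z_i$ none of whose variables occur in $R$, and number the others so that $|z_1|$ is largest.

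Let $k$ run through the above sequence and put $A=w_{1,k}/2$. Eventually $\bx(A)$ is the sum of the terms $(i,l)$ with $l<k$. Their weights are $o(A)$, so $h(\bx(A))=o(A)$ by Lemma~\ref{lem:truncation}. The tuples of level $A$ and weight at most $2A$ are the empty tuple and the single indices $(i,k)$ with $|z_i|=|z_1|$. By \eqref{eq:hadamard}, all other tuples have weight greater than $(2+\tau)A$ for a fixed $\tau>0$. So \eqref{eq:taylor} and Lemma~\ref{lem:tail}(iii) give
\[
\Big|R(\bx(A))+\sum_{|z_i|=|z_1|}b_i\,z_i^{n_k}\Big|\le e^{-(2+\tau)A+o(A)},\qquad b_i=(\partial_{\bc_{i,k}}R)(\bx(A)).
\]
The numbers $R(\bx(A))$ and $b_i$ have height $o(A)$. The quotient of $z_1^{n_k}$ by $1$, or by any other $z_i^{n_k}$, has height $\gg A$. Lemma~\ref{lem:units}(ii), with $\e$ small enough, therefore gives $|b_1|\le e^{-\tau A/2}$ eventually. By \eqref{eq:liouville} we get $b_1=0$.

Let $j$ be the largest integer such that $Y_{1,j}$ occurs in $R$. Divide the equation $b_1=0$ by $c_kn_k^j$ and let $k\to\infty$. This gives $(\partial R/\partial Y_{1,j})(\bxi)=0$, which contradicts the minimality of $\deg R$.
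\end{proof}

\end{document}
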